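\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A numerical criterion for linear syzygies]{A numerical criterion for projective normality and linear syzygies on Calabi-Yau and hyperk\"ahler varieties}
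\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem of Saint-Donat and Reider type for syzygies in every dimension. In the first part we show that an ample line bundle $L$ on a smooth projective $n$-fold with numerically trivial canonical class is very ample, projectively normal and satisfies $N_p$ as soon as $L\cdot C\geq c_n(p+1)$ for every curve $C$. The constant $c_n$ is explicit, no multiple of $L$ is taken, and the linear growth in $p$ is optimal. In the second part we deduce a criterion in terms of the Beauville form for hyperk\"ahler varieties of arbitrary deformation type. In particular, within a fixed deformation type, a primitively polarized hyperk\"ahler variety of Picard number one has linear syzygies for a number of steps that grows at least linearly with the square of the polarization.
\end{abstract}

\maketitle

\section*{Introduction}

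This article concerns the equations and syzygies of a variety with trivial canonical class embedded by a given ample line bundle, which may well be primitive. We first recall what is known and state the main result. We then specialize to hyperk\"ahler varieties, where the hypothesis can be checked in a lattice.

\subsection{Varieties with trivial canonical class}
Saint-Donat \cite{SD} proved two kinds of statements about an ample line bundle $L$ on a $K3$ surface. The first is that $3L$ is always projectively normal. The second, which is finer, is that $L$ itself is projectively normal, with ideal generated by quadrics, unless the surface contains certain curves of small degree. The second statement was extended to the property $N_p$ by K\"uronya and Lozovanu \cite{KL} for abelian surfaces, and by Agostini, K\"uronya and Lozovanu \cite{AKL} for $K3$ surfaces.

\begin{theorem}[\cite{AKL}, Theorem A]\label{surf}
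Let $S$ be a smooth projective surface with $K_S=0$ and let $L$ be ample with $L^2\geq 5(p+2)^2$. Then $L$ satisfies $N_p$ if and only if $S$ contains no elliptic curve $F$ with $L\cdot F\leq p+2$.
\end{theorem}

In higher dimension the literature deals mostly with statements of the first kind. Gallego and Purnaprajna \cite{GP} showed that $8L$ is projectively normal on a Calabi-Yau threefold. Mukherjee and Raychaudhury \cite{MR} showed the same for $15L$ on a regular fourfold with trivial canonical bundle. In any dimension, effective base point freeness (\cite{AS}, and recently \cite{OA}) combined with the theorems of Ein--Lazarsfeld \cite{EL} or Bangere--Lacini \cite{BL} gives $N_p$ for explicit multiples of $L$. These arguments factor the line bundle into globally generated ones, so they do not apply to a generator of the Picard group. Numerical criteria for $L$ itself are known on abelian varieties (see \cite{LPP}, \cite{Ji}), where the proofs use the group law.

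We prove a statement of the second kind in all dimensions. For an ample line bundle $L$ on $X$ put
\[
\delta(L)=\min\{L\cdot C \mid C\subseteq X \text{ an integral curve}\},
\]
and for $n\geq 2$ put $c_n=(2n+1)^{n(n+6)}$.

\begin{thmA}
Let $X$ be a smooth complex projective variety of dimension $n\geq 2$ with $K_X\equiv 0$, let $L$ be an ample line bundle on $X$, and let $p\geq 0$.
\begin{itemize}
\item[(1)] If $\delta(L)\geq c_n(p+1)$, then $L$ is very ample and satisfies $N_p$.
\item[(2)] If $\delta(L)\geq c_n$, then the section ring of $L$ is a Koszul algebra.
\item[(3)] Conversely, if $L$ satisfies $N_p$ and $\delta(L)$ is attained on a curve of positive arithmetic genus, then $\delta(L)\geq p+3$.
\end{itemize}
The same holds if $K_X\equiv0$ is replaced by the weaker condition that $L-4(2n+1)^nK_X$ is nef.
\end{thmA}

Thus a nonlinear syzygy among the first $p$ steps of the resolution always forces a curve of degree less than $c_n(p+1)$. No separate assumption is made on $L^n$, on Seshadri constants, or on the Hodge numbers of $X$. Part (3) is a consequence of \cite{EGHP}. Applied to products with an elliptic curve, it shows that the linear growth in $p$ cannot be improved. If $X$ contains no smooth rational curve, Theorem A determines the number of linear steps of the resolution up to a factor depending only on $n$.

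The theorem has two limitations. The constant $c_n$ is very large, so we do not improve the bounds quoted above for multiples of an arbitrary ample line bundle. Also, unlike Theorem \ref{surf}, the hypothesis involves smooth rational curves as well.

The proof has two steps. We first show that $L$ is $k$-very ample for $k$ proportional to $\delta(L)$ (Proposition \ref{kva}). Numerical criteria for separating jets go back to Demailly \cite{Dem}; what we need is a bound that is linear in the length of an arbitrary finite subscheme. We then show that $k$-very ampleness implies $N_p$ for $p$ proportional to $k$ (Theorem \ref{secant}). Up to a constant, this is a higher dimensional form of the relation between secant planes and syzygies proposed for curves by Green and Lazarsfeld \cite{GL}.

For the second step we work with diagonals in $X^{p+2}$, following Green \cite{Gr} and Inamdar \cite{In}, and we use multiplier ideals there, following Lazarsfeld, Pareschi and Popa \cite{LPP}. In place of the group law we use the ideal of maximal minors of a map that evaluates jets of high order at one point and of lower order at the other $p+1$ points. Its multiplier ideal may be smaller than the ideal of the diagonals, but we show that it contains the alternating sections that matter. The use of the alternating part goes back to Voisin \cite{Vo} and Ein--Lazarsfeld--Yang \cite{ELY}. For its relation with $k$-very ampleness in the asymptotic setting, see Agostini \cite{Ag}.

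\subsection{Hyperk\"ahler varieties}
For a $K3$ surface of Picard number one, Voisin's solution of the generic Green conjecture \cite{Vo} shows that the primitive polarization $L$ satisfies $N_p$ for $p$ up to about $L^2/4$. Much less is known for hyperk\"ahler varieties of dimension $2n\geq 4$. For three of the known deformation types, \cite{MR} proves that $(2n-1)B$ is projectively normal for $B$ ample and globally generated, with two possible exceptions. R\'ios Ortiz, Rojas and Song \cite{RRS} prove projective normality, and study the syzygies, of general fourfolds of $K3^{[2]}$ type of squares $4$ and $6$.

Let $q$ be the Beauville form of $X$, let $\dv(L)$ be the divisibility of $L$, and let $e$ be the exponent of the discriminant group of $H^2(X,\mathbb{Z})$. The number $e$ depends only on the deformation type.

\begin{thmB}
Let $X$ be a projective hyperk\"ahler variety of dimension $2n$, let $L$ be an ample line bundle on $X$, and let $p\geq 0$. Put $c=c_{2n}$.
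\begin{itemize}
\item[(1)] If $X$ has Picard number one and $q(L)\geq c\dv(L)(p+1)$, then $L$ is very ample, satisfies $N_p$, and has a Koszul section ring.
\item[(2)] For any Picard number, if $q(L)\geq e^2c^2(p+1)^2$, then $L$ is very ample and satisfies $N_p$ unless $X$ contains an integral curve $C$ with $L\cdot C<c(p+1)$ and $q([C])\leq 0$.
\end{itemize}
In particular, for each deformation type, $N_p$ holds for the very general member of every component of the moduli space of primitively polarized varieties of square at least $ec(p+1)$.
\end{thmB}

The curves in (2) play the part of the elliptic curves in Theorem \ref{surf}. Example \ref{ex} shows that they cannot be omitted from the statement.

Section \ref{prelim} collects the results that we use. Theorem A is proved in Section \ref{secA} and Theorem B in Section \ref{secB}.

\section{Preliminaries and notations}\label{prelim}

We work over $\mathbb{C}$. The variety $X$ is smooth and projective, and $K$ is its canonical class. Line bundles are written additively or multiplicatively as convenient. For $\mathbb{Q}$-divisor classes, $D\preceq D'$ means that $D'-D$ is nef.

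\subsection{Syzygies and higher order embeddings}
For an ample and globally generated line bundle $L$ we write $V=H^0(L)$ and $R(L)=\bigoplus_{m\geq0}H^0(mL)$, and we define the vector bundle $M_L$ by
\[
0\to M_L\to V\otimes\OO_X\to L\to 0.
\]

\begin{definition}
A very ample line bundle $L$ satisfies $N_0$, or is projectively normal, if $\operatorname{Sym}V\to R(L)$ is surjective. It satisfies $N_p$ if in addition, for $1\leq i\leq p$, the $i$-th term of the minimal free resolution of $R(L)$ over $\operatorname{Sym}V$ is generated in degree $i+1$. The ring $R(L)$ is Koszul if $\mathbb{C}$ has a linear free resolution over $R(L)$. A line bundle $L$ is $k$-very ample if $H^0(L)\to H^0(L|_\xi)$ is surjective for every finite subscheme $\xi$ of length at most $k+1$.
\end{definition}

The following criterion is standard (see \cite{EL}, or \cite{MR}, Theorem 1.2).

\begin{theorem}\label{crit}
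Let $L$ be very ample. If $H^1(\bigwedge^{N}M_L\otimes L^{\otimes m})=0$ for $1\leq N\leq p+1$ and all $m\geq1$, then $L$ satisfies $N_p$.
\end{theorem}

For the converse direction we use a result of Eisenbud, Green, Hulek and Popescu.

\begin{theorem}[\cite{EGHP}, Theorem 1.1]\label{eghp}
Suppose that $L$ satisfies $N_p$ with $p\geq1$, and let $\Pi\subseteq\mathbb{P}(V)$ be a linear space of dimension at most $p$. If $X\cap\Pi$ is finite, then its length is at most $\dim\Pi+1$.
\end{theorem}

Let $n=\dim X$. For $m\geq1$ we denote by $P_m$ the bundle of principal parts of $L$ whose fibre at $x$ is $L\otimes\OO_X/\mathfrak{m}_x^m$. It is filtered by the bundles $L\otimes\operatorname{Sym}^j\Omega_X$ with $0\leq j<m$. Hence its rank and determinant are
\begin{equation}\label{det}
r_m=\binom{n+m-1}{n},\qquad \det P_m=r_m\Bigl(L+\frac{m-1}{n+1}K\Bigr).
\end{equation}

\subsection{Multiplier ideals}
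Our reference is \cite{La}. Let $Y$ be a smooth projective variety, $\fa$ a nonzero ideal sheaf and $\lambda>0$ a rational number. A local function $f$ lies in the multiplier ideal $\JJ(\fa^\lambda)$ if and only if
\[
v(f)+a(v)>\lambda\, v(\fa)
\]
for every divisorial valuation $v=\ord_E$ whose centre meets the domain of $f$. Here $a(v)\geq 1$ is the log discrepancy of $E$. Multiplier ideals increase with $\fa$, and $\fa\subseteq\JJ(\fa^\lambda)$ for $\lambda\leq1$. If $I$ is the ideal of a smooth subvariety of codimension $n$, then $\JJ(I^n)=I$.

\begin{theorem}[\cite{La}, 9.4.15 and 9.6.21]\label{nadel}\leavevmode
\begin{itemize}
\item[(1)] (Nadel) Let $G$ and $P$ be line bundles such that $\fa\otimes G$ is globally generated and $P-K_Y-\lambda G$ is ample. Then $H^i(P\otimes\JJ(\fa^\lambda))=0$ for $i>0$.
\item[(2)] (Skoda) $\JJ(\fa^{\dim Y})\subseteq\fa$.
\end{itemize}
\end{theorem}

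\begin{theorem}[Angehrn--Siu \cite{AS}]\label{as}
If $L$ is ample on a smooth projective $n$-fold, then $K+mL$ is globally generated for $m\geq\binom{n+1}{2}+1$.
\end{theorem}

We will need two local estimates.

\begin{lemma}\label{disc}
Let $I_1,\dots,I_N$ be the ideals of smooth subvarieties of codimension $n$ in $Y$, any collection of which meets transversally. Then $\bigcap I_i=\prod I_i$, and $a(v)\geq n\sum v(I_i)$ for every divisorial valuation $v$.
\end{lemma}

\begin{proof}
At any point, those $I_i$ that are nontrivial are generated by disjoint sets of $n$ elements $y_{ij}$ of a regular system of parameters. This gives the first claim. The divisor $\prod y_{ij}=0$ has simple normal crossings, so it is log canonical. Taking the point in the centre of $v$, we get $a(v)\geq\sum v(y_{ij})\geq n\sum v(I_i)$.
\end{proof}

\begin{lemma}\label{lech}
Let $I$ be the ideal of a subscheme of length $k\geq1$ of a smooth $n$-fold. Then $\length(\OO/I^b)<(b+n)^nk$ for every $b\geq1$.
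\end{lemma}

\begin{proof}
We may work at one point. Let $Q\subseteq I$ be a reduction generated by a regular sequence. By Lech's inequality \cite{Le} for the multiplicity, $\length(\OO/Q)=e(I)\leq n!\,k$. Since $\bigoplus Q^j/Q^{j+1}$ is a polynomial ring in $n$ variables over $\OO/Q$, we have
\[
\length(\OO/I^b)\leq\length(\OO/Q^b)\leq\binom{b+n-1}{n}n!\,k<(b+n)^nk.\qedhere
\]
\end{proof}

\subsection{Hyperk\"ahler varieties}\label{hk}
We refer to \cite{Hu} and \cite{De}. A hyperk\"ahler variety is a simply connected smooth projective variety $X$ such that $H^0(\Omega^2_X)$ is spanned by a symplectic form. The lattice $\Lambda=H^2(X,\mathbb{Z})$ carries the Beauville form $q$. This form is integral and nondegenerate, it is positive on ample classes, and it has exactly one positive direction on the N\'eron--Severi group. The divisibility $\dv(L)$ is the positive generator of $q(L,\Lambda)$.

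Let $\Lambda^\vee\subseteq\Lambda\otimes\mathbb{Q}$ be the dual lattice and let $e$ be the exponent of $\Lambda^\vee/\Lambda$. If $L$ is primitive, then $\dv(L)$ divides $e$. In dimension $2n\geq4$ one has $e=2n-2$ for $K3^{[n]}$ type, $e=2n+2$ for generalized Kummer type, and $e=2$ and $e=3$ for O'Grady's types of dimension $6$ and $10$.

A curve $C$ defines a class $[C]\in\Lambda^\vee$ by $q([C],\alpha)=\alpha\cdot C$. This class is real and orthogonal to the symplectic form, so $e[C]$ lies in the N\'eron--Severi group.

\section{Proof of Theorem A}\label{secA}

In this section $X$ has dimension $n\geq2$ and $L$ is ample. We first pass from degrees of curves to higher order embeddings. We begin with a lower bound for Hilbert functions.

\begin{lemma}\label{hilb}
Let $B$ be ample and globally generated, and let $Z\subseteq X$ be a closed subscheme of dimension $d\geq0$. Let $P$ be a line bundle with $H^i(Z,P+jB)=0$ for all $i>0$ and $j\geq0$. Then $h^0(Z,P+jB)\geq B^d\cdot Z$ for $j\geq d$.
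\end{lemma}

\begin{proof}
This is clear for $d=0$. For $d\geq1$, a general section of $B$ avoids the associated points of $Z$. It cuts out a subscheme $Z'\subset Z$ of dimension $d-1$ with $B^{d-1}\cdot Z'=B^d\cdot Z$. The sequences
\[
0\to\OO_Z(P+jB)\to\OO_Z(P+(j+1)B)\to\OO_{Z'}(P+(j+1)B)\to0\qquad(j\geq0)
\]
are exact on global sections, and they show that $Z'$ and $P+B$ satisfy the hypothesis. We conclude by induction.
\end{proof}

\begin{proposition}\label{kva}
Assume that $2K\preceq L$, and let $k\geq1$. If $\delta(L)\geq 3^n(n+1)^{4n}k$, then $L$ is $(k-1)$-very ample.
\end{proposition}

\begin{proof}
Put $B=K+(n^2+1)L$. By Theorem \ref{as}, both $B$ and $B-L$ are globally generated. In particular $L\preceq B$ and $B$ is ample. Intersecting with general members of $|B|$, we see that
\begin{equation}\label{deg}
B^d\cdot Z\geq\delta(L)\quad\text{for every closed subscheme $Z\subseteq X$ of dimension $d\geq1$.}
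\end{equation}
Put
\[
G=K+(n+1)B,\qquad b=3n(n+1)^3,\qquad \lambda=n/b.
\]
We have $G=(n+2)K+(n+1)(n^2+1)L\preceq(n+1)^3L$, so $\lambda G\preceq\frac13L$. Hence $B-\lambda G$ and $L-K-\lambda G$ are ample.

Let $\xi$ be a nonempty subscheme of length at most $k$, with ideal $I$. Let $W=H^0(G\otimes I^b)$ and let $\fb\subseteq I^b$ be its base ideal. Put $J=\JJ(\fb^\lambda)$, with $J=0$ if $W=0$. By Skoda's theorem,
\[
\fb\subseteq J\subseteq\JJ(I^n)\subseteq I.
\]
Let $Z\supseteq\xi$ be the subscheme defined by $J$. We claim that $Z$ is finite.

For $j\geq1$, the higher cohomology of $K+jB$ and of $(K+jB)\otimes J$ vanishes, by the theorems of Kodaira and Nadel. So $Z$ and $P=K+B$ satisfy the hypothesis of Lemma \ref{hilb}, and $H^0(G)\to H^0(Z,G)$ is surjective. The kernel of this map contains $W$, because $\fb\subseteq J$. With $d=\dim Z$, Lemmas \ref{hilb} and \ref{lech} give
\[
B^d\cdot Z\leq h^0(Z,G)\leq\dim H^0(G)/W\leq\length(\OO_X/I^b)<(b+n)^nk\leq\delta(L),
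\]
where we used $b+n\leq3(n+1)^4$. By \eqref{deg} we have $d=0$, as claimed.

Finally $H^1(L\otimes J)=0$ by Nadel vanishing. So $H^0(L)$ surjects onto $H^0(L|_Z)$. Since $Z$ is finite, the latter surjects onto $H^0(L|_\xi)$.
\end{proof}

We now pass from higher order embeddings to syzygies. For the rest of this section we fix
\[
s=(2n+1)^n,\qquad t=(2n+1)s-1,\qquad r=r_s,\qquad \mu=\frac{1}{2sr}.
\]
The next lemma explains the choice of $s$.

\begin{lemma}\label{num}
We have $r_t<sr$ and $r\leq s^n$. If $4sK\preceq L$, then
\[
\mu\det P_t\preceq\tfrac34L,\qquad \mu\det P_s\preceq\tfrac1{25}L,\qquad K\preceq\tfrac1{25}L.
\]
\end{lemma}

\begin{proof}
We have $r=\prod_{j=0}^{n-1}\frac{s+j}{1+j}\leq s^n$ and $r_t/r=\prod_{j=0}^{n-1}\frac{t+j}{s+j}\leq(t/s)^n<s$. Thus $\mu r_t<\frac12$. Moreover $\frac{t-1}{n+1}<2s$, so $\frac{m-1}{n+1}K\preceq\frac12L$ for $1\leq m\leq t$. By \eqref{det}, $\det P_m\preceq\frac32r_mL$ for these $m$. The claims follow, since $\mu r=\frac1{2s}$ and $s\geq25$.
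\end{proof}

Fix $N\geq1$. Let $Y=X^{N+1}$, with points $(x_0,\dots,x_N)$ and projections $\pi_0,\dots,\pi_N$. For $1\leq i\leq N$ let $I_i$ be the ideal of $\Delta_i=\{x_0=x_i\}$. These subvarieties satisfy the hypothesis of Lemma \ref{disc}. With $V=H^0(L)$, consider the two evaluation maps
\[
V\otimes\OO_Y\longrightarrow\mathscr{E}:=\pi_0^*P_t\oplus\bigoplus_{i=1}^N\pi_i^*P_s,
\qquad\qquad
V\otimes\OO_Y\longrightarrow\bigoplus_{i=1}^N\pi_i^*L.
\]
Let $\rho=r_t+Nr$ be the rank of $\mathscr{E}$. We denote by $\fa$ the ideal of $\rho\times\rho$ minors of the first map, and by $\fd$ the ideal of $N\times N$ minors of the second. By construction $\fa\otimes\det\mathscr{E}$ is globally generated. The next two lemmas bound the vanishing of $\fa$ from below and from above.

\begin{lemma}\label{lower}
For $1\leq i\leq N$ we have $\fa\subseteq I_i^{\,2nsr}$.
\end{lemma}

\begin{proof}
We work near a point of $\Delta_i$, with the same analytic coordinates and the same trivialization of $L$ on the factors $0$ and $i$. The columns of the matrix of the first map are indexed by the elements $f$ of a basis of $V$. Among its rows are $\partial^\alpha f(x_0)$ for $|\alpha|<t$, and $\partial^\beta f(x_i)$ for $|\beta|<s$. By Taylor's formula,
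\[
\partial^\beta f(x_i)-\sum_{|\gamma|<t-|\beta|}\frac{(x_i-x_0)^\gamma}{\gamma!}\,\partial^{\beta+\gamma}f(x_0)\ \in\ I_i^{\,t-|\beta|}\subseteq I_i^{\,t-s+1}.
\]
So after row operations, $r$ of the rows have all their entries in $I_i^{\,t-s+1}=I_i^{\,2ns}$.
\end{proof}

The upper bound is the main point of the proof. It holds however the points collide, and its coefficients do not depend on $N$.

\begin{lemma}\label{upper}
Assume that $L$ is $(\rho-1)$-very ample. Then $\fa$ and $\fd$ are nonzero, and every divisorial valuation $v$ on $Y$ satisfies
\[
v(\fa)\ \leq\ rt\sum_{i=1}^Nv(I_i)+rs\,v(\fd).
\]
\end{lemma}

\begin{proof}
Both evaluation maps are surjective where $x_0,\dots,x_N$ are distinct, so $\fa$ and $\fd$ are nonzero.

\smallskip\noindent\emph{Step 1: reduction to an arc.} Write $v=\ord_E$ with $E$ a prime divisor on a smooth model of $Y$, and put $O=\mathbb{C}[[u]]$. A formal arc transversal to $E$ at a general point gives a morphism $\gamma\colon\operatorname{Spec}O\to Y$. The order along $\gamma$ agrees with $v$ on $\fa$, on $\fd$, and on the ideals of all the diagonals $\{x_i=x_j\}$. In particular the components $\gamma_0,\dots,\gamma_N\in X(O)$ of $\gamma$ are pairwise distinct.

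Choose an affine open set $U\subseteq X$ that contains all the points $\gamma_i(0)$ and on which $L$ is trivial. Put $T=\OO(U)\otimes_{\mathbb{C}}O$, and let $\fp_i$ be the kernel of the map $T\to O$, $f\mapsto f(\gamma_i)$. The pullback of $P_m$ by $\gamma_i$ is $T/\fp_i^m$. Since $T$ is smooth over $O$, the modules $\fp_i^j/\fp_i^{j+1}$ are free over $O$, and $f\in T$ acts on them by the scalar $f(\gamma_i)$. So multiplication by $f$ on $T/\fp_i^s$ has determinant $f(\gamma_i)^r$, and
\begin{equation}\label{norm}
\length T/(\fp_i^s+fT)=r\cdot\ord_uf(\gamma_i).
\end{equation}

\smallskip\noindent\emph{Step 2: the order of an ideal of minors.} Let $(\fq_i)$ be either of the lists $(\fp_0^t,\fp_1^s,\dots,\fp_N^s)$ and $(\fp_1,\dots,\fp_N)$. The ring $T/\bigcap\fq_i$ is an $O$-submodule of $\bigoplus T/\fq_i$, so it is free of rank at most $\rho$. Its reduction modulo $u$ is therefore the coordinate ring of a subscheme of $X$ of length at most $\rho$. By the hypothesis and Nakayama's lemma, $V\otimes O\to T/\bigcap\fq_i$ is surjective.

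It follows that the pullback by $\gamma$ of the corresponding evaluation map has the same cokernel as $T\to\bigoplus T/\fq_i$. The order of its ideal of maximal minors is the length of this cokernel. Applying repeatedly the exact sequence
\[
0\to T/(\fq\cap\fq')\to T/\fq\oplus T/\fq'\to T/(\fq+\fq')\to0,
\]
we obtain
\begin{align}
v(\fd)&=\sum_{i=1}^Ne_i,\qquad\text{where } e_i=\length T\Big/\Bigl(\fp_i+\bigcap_{1\leq j<i}\fp_j\Bigr),\label{vd}\\
v(\fa)&=\sum_{i=1}^N\length T\Big/\Bigl(\fp_i^s+\Bigl(\fp_0^t\cap\bigcap_{1\leq j<i}\fp_j^s\Bigr)\Bigr).\label{va}
\end{align}
Here an empty intersection is $T$. We also have $v(I_i)=\length T/(\fp_i+\fp_0)$.

\smallskip\noindent\emph{Step 3: comparison.} Since $T/\fp_i=O$ is a discrete valuation ring, there are elements
\[
f_i\in\bigcap_{1\leq j<i}\fp_j,\quad g_i\in\fp_0\qquad\text{with}\qquad\ord_uf_i(\gamma_i)=e_i,\quad\ord_ug_i(\gamma_i)=v(I_i).
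\]
The element $g_i^tf_i^s$ lies in $\fp_0^t\cap\bigcap_{1\leq j<i}\fp_j^s$. By \eqref{norm}, the $i$-th term of \eqref{va} is at most $r(t\,v(I_i)+se_i)$. Summing over $i$ and using \eqref{vd} proves the lemma.
\end{proof}

\begin{proposition}\label{sandwich}
If $L$ is $(\rho-1)$-very ample, then
\[
\fd\cap(I_1\cdots I_N)\ \subseteq\ \JJ(\fa^\mu)\ \subseteq\ I_1\cap\dots\cap I_N.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lower} we have $\JJ(\fa^\mu)\subseteq\JJ(I_i^n)=I_i$, which is the second inclusion.

Let $f$ be a local section of $\fd\cap(I_1\cdots I_N)$, let $v$ be a divisorial valuation whose centre meets its domain, and put $\sigma=\sum v(I_i)$. Then $v(f)\geq\frac12\sigma+\frac12v(\fd)$. Since $\mu rt=n+\frac12-\frac1{2s}$ and $\mu rs=\frac12$, Lemma \ref{upper} gives
\[
\mu\,v(\fa)\leq\Bigl(n-\frac1{2s}\Bigr)\sigma+\frac12\sigma+\frac12v(\fd)\leq\Bigl(n-\frac1{2s}\Bigr)\sigma+v(f).
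\]
Now $(n-\frac1{2s})\sigma<a(v)$. This follows from Lemma \ref{disc} if $\sigma>0$, and from $a(v)\geq1$ if $\sigma=0$. Hence $f\in\JJ(\fa^\mu)$.
\end{proof}

We can now relate higher order embeddings to syzygies.

\begin{theorem}\label{secant}
Let $p\geq0$ and $k=2s^{n+1}(p+1)$. Assume that $4sK\preceq L$ and that $L$ is $(k-1)$-very ample. Then
\begin{itemize}
\item[(1)] $L$ satisfies $N_p$;
\item[(2)] $R(L)$ is Koszul.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of (1)]
Fix $1\leq N\leq p+1$ and $m\geq1$. By Theorem \ref{crit} it suffices to show that $H^1(\bigwedge^NM_L\otimes L^{\otimes m})=0$. By Lemma \ref{num} we have $\rho\leq(s+N)r\leq k$, so Proposition \ref{sandwich} applies. Put
\[
J=\JJ(\fa^\mu),\qquad\mathscr{L}=\bigotimes_{i=1}^N\pi_i^*L,\qquad
\mathscr{F}=\pi_{0*}(J\otimes\mathscr{L})\ \subseteq\ \pi_{0*}\mathscr{L}=V^{\otimes N}\otimes\OO_X.
\]

The class $m\pi_0^*L+\mathscr{L}-K_Y-\mu\det\mathscr{E}$ equals
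\[
\pi_0^*(mL-K-\mu\det P_t)+\sum_{i=1}^N\pi_i^*(L-K-\mu\det P_s),
\]
which is ample by Lemma \ref{num}. Nadel vanishing gives $H^1(Y,J\otimes\mathscr{L}\otimes\pi_0^*L^{\otimes m})=0$. By the Leray spectral sequence, $H^1(X,\mathscr{F}\otimes L^{\otimes m})$ injects into this group, so it vanishes too. It remains to show that $\bigwedge^NM_L$ is a direct summand of $\mathscr{F}$.

Regard $\bigwedge^NM_L$ as the sheaf of alternating tensors in $M_L^{\otimes N}$. We claim that
\begin{equation}\label{incl}
\textstyle\bigwedge^NM_L\ \subseteq\ \mathscr{F}\ \subseteq\ M_L^{\otimes N}.
\end{equation}
The direct image of the restriction $\mathscr{L}\to\mathscr{L}|_{\Delta_i}$ is the map on $V^{\otimes N}\otimes\OO_X$ that applies $V\otimes\OO_X\to L$ to the $i$-th factor. The intersection of the kernels of these $N$ maps is $M_L^{\otimes N}$. As $J\subseteq I_i$ for every $i$, the second inclusion follows.

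For the first inclusion, let $w_1,\dots,w_N$ be sections of $M_L$ over an open set $U$. Thus each $w_j$ is a map $U\to V$ such that the section $w_j(x_0)$ vanishes at $x_0$. Up to a nonzero constant, $w_1\wedge\dots\wedge w_N$ is the section
\[
\det\bigl(w_j(x_0)(x_i)\bigr)_{1\leq i,j\leq N}
\]
of $\mathscr{L}$ over $U\times X^N$. The $i$-th row vanishes on $\Delta_i$, so this section lies in $I_1\cdots I_N\otimes\mathscr{L}$. Expanding the $w_j$ in a basis of $V$ writes it as an $\OO(U)$-linear combination of the minors that generate $\fd$. By Proposition \ref{sandwich} it lies in $J\otimes\mathscr{L}$. This proves \eqref{incl}.

The antisymmetrization $M_L^{\otimes N}\to\bigwedge^NM_L$, restricted to $\mathscr{F}$, splits the first inclusion in \eqref{incl}.
\end{proof}

\begin{proof}[Proof of (2)]
We use chains of diagonals, as in \cite{IM} and \cite{LPP}. Let $\fa$ be the ideal on $X\times X$ constructed above for $N=1$, and let $I$ be the ideal of the diagonal. Here $\fd$ is the unit ideal. So Lemma \ref{upper} says that $I^{rt}$ is contained in the integral closure of $\fa$, a property that is preserved by pullback.

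On $X^{l+1}$, for $1\leq j\leq l$, let $\fa_j$ and $\mathscr{I}_j$ be the pullbacks of $\fa$ and $I$ under $(x_0,\dots,x_l)\mapsto(x_{j-1},x_j)$. We claim that
\[
\JJ\bigl((\fa_1\cdots\fa_l)^\mu\bigr)=\mathscr{I}_1\cdots\mathscr{I}_l .
\]
The inclusion $\subseteq$ follows from Lemmas \ref{lower} and \ref{disc}. For the other inclusion, let $v$ be a divisorial valuation and put $\sigma=\sum v(\mathscr{I}_j)$. By Lemma \ref{disc},
\[
\mu\,v(\fa_1\cdots\fa_l)\leq\mu rt\,\sigma\leq\bigl(n+\tfrac12\bigr)\sigma<a(v)+\sigma,
\]
which proves the claim.

The ideal $\fa_1\cdots\fa_l$ becomes globally generated after twisting by at most one copy of $\det P_t$ and one copy of $\det P_s$ from each factor. Since $\frac34+\frac1{25}+\frac1{25}<1$, Lemma \ref{num} and Nadel vanishing give
\begin{equation}\label{chain}
H^1\bigl(X^{l+1},\mathscr{I}_1\cdots\mathscr{I}_l\otimes(L^{\boxtimes l}\boxtimes L^{\otimes m})\bigr)=0\qquad(l,m\geq1).
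\end{equation}

For $l\geq0$ and $m\geq1$ let $E_{l,m}$ be the space of global sections of the sheaf in \eqref{chain}. Then $E_l=\bigoplus_{m\geq1}E_{l,m}$ is a graded module over $R=R(L)$ through the last factor, with $E_{l,m}$ in degree $l+m$. Note that $E_0=R_+$. Restricting from $X^{l+2}$ to the diagonal $x_l=x_{l+1}$ and using \eqref{chain}, we obtain exact sequences
\[
0\to E_{l+1,m}\to E_{l,1}\otimes R_m\to E_{l,m+1}\to0\qquad(m\geq1).
\]
Hence $0\to E_{l+1}\to E_{l,1}\otimes R\to E_l\to0$ is exact for every $l\geq0$. These sequences splice to a linear free resolution of $R_+$, and so of $\mathbb{C}$.
\end{proof}

We are ready to prove Theorem A, which we restate in its general form.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n\geq2$, let $L$ be an ample line bundle such that $L-4(2n+1)^nK$ is nef, and let $p\geq0$.
\begin{itemize}
\item[(1)] If $\delta(L)\geq c_n(p+1)$, then $L$ is very ample and satisfies $N_p$.
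\item[(2)] If $\delta(L)\geq c_n$, then $R(L)$ is Koszul.
\item[(3)] If $L$ satisfies $N_p$ and $\delta(L)=L\cdot C$ for an integral curve $C$ with $p_a(C)>0$, then $\delta(L)\geq p+3$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of (1) and (2)]
Since $2\cdot3^n\leq(2n+1)^n$ for $n\geq2$, we have
\[
3^n(n+1)^{4n}\cdot2s^{n+1}\leq(2n+1)^{n+4n+n(n+1)}=c_n.
\]
Also $4sK\preceq L$ implies $2K\preceq L$. If $\delta(L)\geq c_n(p+1)$, then Proposition \ref{kva} shows that $L$ is $(k-1)$-very ample for $k=2s^{n+1}(p+1)$. Theorem \ref{secant} gives (1), and with $p=0$ it gives (2).
\end{proof}

\begin{proof}[Proof of (3)]
Put $d=\delta(L)$. The curve $C\subset\mathbb{P}(V)$ is not a rational normal curve. So $d\geq3$, and $C$ spans a linear space of dimension at most $d-1$. Suppose that $d\leq p+2$; in particular $p\geq 1$. A general hyperplane section of $C$ consists of $d$ points, which span a linear space $\Pi$ of dimension at most $d-2\leq p$. By Theorem \ref{eghp}, $X\cap\Pi$ has dimension $j\geq1$.

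Let $Z$ be a $j$-dimensional component of $X\cap\Pi$. A general subspace $\Pi'\subset\Pi$ of codimension $j$ meets $X$ in a finite scheme of length at least $\deg Z$. By Theorem \ref{eghp} again, $\deg Z\leq\dim\Pi'+1\leq d-2$. Then $Z$ contains a curve of degree at most $d-2$, contrary to the definition of $\delta(L)$.
\end{proof}

\section{Proof of Theorem B}\label{secB}

In this section $X$ is a hyperk\"ahler variety of dimension $2n$ and $L$ is ample. We keep the notation of \S\ref{hk}. To apply Theorem A we estimate degrees of curves by means of the Beauville form.

\begin{lemma}\label{lattice}
Let $C\subset X$ be an integral curve.
\begin{itemize}
\item[(1)] If $X$ has Picard number one, then $L\cdot C\geq q(L)/\dv(L)$.
\item[(2)] If $q([C])>0$, then $e^2(L\cdot C)^2\geq q(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (1), the class $[C]$ lies in $\Lambda^\vee\cap\mathbb{Q}L$, which is generated by $L/\dv(L)$. So the positive number $L\cdot C=q(L,[C])$ is an integral multiple of $q(L)/\dv(L)$.

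In (2), the class $D=e[C]$ is an integral divisor class, so $q(D)\geq1$. The Hodge index inequality for $q$ gives $e^2(L\cdot C)^2=q(L,D)^2\geq q(L)q(D)\geq q(L)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Under the hypothesis of (1), Lemma \ref{lattice}(1) gives $\delta(L)\geq c(p+1)$. We conclude by Theorem \ref{main}.

In (2), suppose that $L$ is not very ample or fails $N_p$. By Theorem \ref{main} there is an integral curve $C$ with $L\cdot C<c(p+1)$. Then $e^2(L\cdot C)^2<q(L)$, so $q([C])\leq0$ by Lemma \ref{lattice}(2).

For the last statement, a very general deformation of a polarized hyperk\"ahler variety has Picard number one, by the local Torelli theorem. A primitive polarization has $\dv(L)\leq e$. So (1) applies.
\end{proof}

We end with an example. It shows, in every dimension, that a large square alone does not give $N_p$.

\begin{example}\label{ex}
Let $S\to\mathbb{P}^1$ be a projective elliptic $K3$ surface, let $X=S^{[n]}$, and let $f\colon X\to\operatorname{Sym}^n\mathbb{P}^1=\mathbb{P}^n$ be the induced fibration. Put $H=f^*\OO(1)$ and fix a very ample line bundle $L_0$ on $X$. A general fibre of $f$ is a product $A=F_1\times\dots\times F_n$ of elliptic curves, and $L_0|_A$ is an exterior product of line bundles of a common degree $d\geq3$.

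Let $L=L_0+kH$ with $k\geq n$. The fibre $A$ is cut out by $n$ sections of $H$. Hence $L\otimes\mathscr{I}_A$ is globally generated, and $H^0(L)\to H^0(L|_A)$ is surjective by the Koszul complex and Kodaira vanishing. The elliptic curve $F_1\times\{\mathrm{pt}\}$ is cut out on $A$ by sections of $L|_A$, so it is a linear section of $X$. It has degree $d$ and spans a $\mathbb{P}^{d-1}$. A general hyperplane of this span is a $\mathbb{P}^{d-2}$ meeting $X$ in exactly $d$ points. By Theorem \ref{eghp}, $L$ fails $N_{d-2}$ for every $k\geq n$, although $q(L)=q(L_0)+2kd$ is unbounded.
\end{example}

\end{document}
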